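\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ep}{\mathrm{Ep}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Real symplectic groups are invariably generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n\ge 2$ no proper subgroup of $\Sp_{2n}(\BR)$, closed or not, meets all the conjugacy classes. The same holds over every field of characteristic $\ne 2$ that contains a non-square, and over $\BF_q[t]$ for odd $q$. Thus in every odd characteristic there are finitely generated linear groups which are invariably generated but not virtually solvable. This answers, in those characteristics, a question of Kantor, Lubotzky and Shalev.
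\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Jordan, a proper subgroup of a finite group misses some conjugacy class. Kantor, Lubotzky and Shalev \cite{KLS} asked whether a linear group with this property has to be virtually solvable. Goffer and Noskov \cite{GN} took up the case of Lie groups. They proved that a proper \emph{closed} subgroup of $\SL_2(\BR)$ misses a class, and pointed out the difficulty of the problem for arbitrary subgroups. To the best of our knowledge, Jordan's property has not been established for any connected non-solvable Lie group, viewed as an abstract group.

We establish it for $\Sp_{2n}(\BR)$, $n\ge 2$. The argument is algebraic and applies to symplectic groups over general fields and rings, including lattices in odd characteristic.

\subsection{Invariable generation}
Following \cite{GN}, call a subgroup \emph{conjugation complete} if it meets every conjugacy class. A group is \emph{invariably generated} (IG) if it has no proper conjugation complete subgroup. Finite groups and abelian groups are IG, and the property passes to quotients and to extensions \cite{W}. Further examples are Thompson's group $F$ \cite{GGJ} and the groups constructed by small cancellation in \cite{GL,Mi}.

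Many linear groups are known not to be IG:
\begin{itemize}
\item non-virtually-solvable algebraic groups over algebraically closed fields \cite{KLS};
\item non-abelian compact connected Lie groups, and $\SL_n(\BR)$ for $n\ge3$ (see \cite{GN});
\item $\mathrm{PSL}_n(K)$ for certain countable fields $K$ of infinite transcendence degree \cite{GN};
\item certain arithmetic groups with the congruence subgroup property \cite{GM}.
\end{itemize}
In the first two cases an algebraic subgroup is conjugation complete. The third shows that a large supply of transcendental elements can also destroy the property. We shall see that this never happens for symplectic groups of rank at least two.

\subsection{Symplectic groups}
Throughout the paper $n\ge 2$, rings are commutative and unital, and $2$ is invertible in all rings and fields. Our first result is:

\begin{theorem}\label{thm:field}
Let $K$ be a field. Every proper conjugation complete subgroup of $\Sp_{2n}(K)$ preserves a non-zero totally isotropic subspace of $K^{2n}$. If $K$ contains a non-square, then $\Sp_{2n}(K)$ is IG.
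\end{theorem}

In particular, an irreducible subgroup of $\Sp_{2n}(K)$ that meets all the classes is the whole group. This is the symplectic analogue of a statement proposed for $\mathrm{GL}_n$ by P.~M.~Neumann \cite[Problem 6.38]{Kou}.

\begin{corollary}\label{cor:Lie}
The groups $\Sp_{2n}(\BR)$ and $\Sp_{2n}(\mathbb{Q}_p)$ are IG as abstract groups.
\end{corollary}

For a ring $A$, let $\Ep_{2n}(A)$ be the subgroup of $\Sp_{2n}(A)$ generated by the elementary symplectic matrices. The two groups coincide when $A$ is local or Euclidean. Over Noetherian rings, the residue fields are the only obstruction:

\begin{theorem}\label{thm:ring}
Let $A$ be a Noetherian ring. Then $\Ep_{2n}(A)$ is IG if and only if $\Sp_{2n}(A/\mathfrak m)$ is IG for every maximal ideal $\mathfrak m$.
\end{theorem}

This applies whenever the residue fields are finite. It thus covers all finitely generated $\mathbb{Z}[\frac12]$-algebras, and the compact groups $\Sp_{2n}(\mathbb{Z}_p)$ for odd $p$. The group $\Sp_{2n}(\BF_q[t])$ is a lattice in the Kazhdan group $\Sp_{2n}(\BF_q(\!(t^{-1})\!))$, so it is finitely generated, and we obtain:

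\begin{corollary}\label{cor:p}
For odd $q$, the finitely generated linear group $\Sp_{2n}(\BF_q[t])$ is IG and is not virtually solvable.
\end{corollary}

The assumption $n\ge2$ is needed here. The group $\SL_2(\BF_q[t])$ acts properly and non-elementarily on a locally finite tree, so it is not IG by \cite{Ge}. We treat neither characteristic $2$ nor the group $\SL_2(\BR)$.

The proofs rest on the fact that a symplectic transvection commutes with its conjugate by any involution. This identity with constants goes back to Tomanov \cite{To} and Gordeev \cite{Go}. Stepanov \cite{St} used it to describe the subgroups that contain the elementary group over a subring. In our situation no such subgroup is given, only individual elements in unknown positions. We also borrow two familiar techniques: filling a unipotent radical by commutators with transvections, as in \cite{SV}, and passing from matrix coefficients to traces, as in \cite{Vi}.

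\section{Definitions and properties of dense symplectic subgroups}

We refer to \cite{Bo} for algebraic groups. Let $e_{\pm1},\ldots,e_{\pm n}$ be a basis of $A^{2n}$, with the standard symplectic form, so that $\ip{e_i}{e_{-i}}=1$ for $i>0$. For vectors $v,w$ with $\ip vw=0$ and a scalar $c$, define a symplectic map by
$$
 T(v,w,c)\,x=x+\ip vx w+\ip wx v+c\ip vx v.
$$
The maps $t_v(c)=T(v,0,c)$ are the \emph{transvections}. With $[g,h]=ghg^{-1}h^{-1}$, direct computation gives
\begin{align}
 T(v,w,c)\,T(v,w',c')&=T(v,w+w',c+c'+\ip w{w'}),\label{eq:prod}\\
 [T(v,w,c),T(v,w',c')]&=t_v(2\ip w{w'}),\label{eq:comm}\\
 g\,T(v,w,c)\,g^{-1}&=T(gv,gw,c)\qquad(g\in\Sp_{2n}),\label{eq:conj}\\
 T(v,\lambda w,0)&=T(\lambda v,w,0)=T(w,\lambda v,0),\label{eq:sym}
\end{align}
and $T(v,\lambda v,0)=t_v(2\lambda)$.

For an ideal $I$, let $\Ep_{2n}(I)$ be the group generated by the elementary matrices $T(e_i,\lambda e_k,0)$ with $k\ne -i$ and $\lambda\in I$. Let $\Ep_{2n}(A,I)$ be its normal closure in $\Ep_{2n}(A)$, and let $\Sp_{2n}(A,I)$ be the kernel of reduction modulo $I$. The following classical facts, due to Vaserstein \cite{Va} and Tits \cite{Ti} respectively, are needed only for Theorem \ref{thm:ring}.

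\begin{lem}\label{lem:classical}
For every ideal $I$ of $A$:
\begin{enumerate}
\item[(a)] $[\Ep_{2n}(A),\Sp_{2n}(A,I)]\le \Ep_{2n}(A,I)$;
\item[(b)] $\Ep_{2n}(A,I^2)\le\Ep_{2n}(I)$.
\end{enumerate}
\end{lem}

For $k\le n$, denote by $d(\tau_1,\ldots,\tau_k)\in\Ep_{2n}(A)$ the element that acts as
$\left(\begin{smallmatrix}\tau_i&-1\\1&0\end{smallmatrix}\right)$
on the span of $e_i,e_{-i}$ for $i\le k$ and fixes the other basis vectors.

\medskip

For the rest of this section, $A$ is an infinite domain with fraction field $K$. We put $V=K^{2n}$, and write $G$ for the algebraic group $\Sp_{2n}$ over an algebraic closure $\overline K$.

\begin{lem}\label{lem:dense}
Let $H$ be a conjugation complete subgroup of $\Ep_{2n}(A)$ that preserves no non-zero totally isotropic subspace of $V$. Then $H$ is Zariski dense in $G$.
\end{lem}

\begin{proof}
Let $L$ be the identity component of the Zariski closure of $H$, and let $m$ be its index in that closure. The group $L$ is defined over $K$ and has a maximal torus $S$ defined over $K$. It contains a conjugate of $d(\tau_1,\ldots,\tau_n)^m$ for all $\tau_i\in A$, and the characteristic polynomials of these elements are dense in a variety of dimension $n$. Each element of $L$ has the same characteristic polynomial as an element of $S$. Hence $\dim S=n$, so $S$ is a maximal torus of $G$.

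Work over the separable closure $K_s$, in a basis of weight vectors for $S$, with weights $\varepsilon_i=-\varepsilon_{-i}$. The Lie algebra $\mathfrak l$ of $L$ is the sum of $\mathrm{Lie}(S)$ and some root spaces. Write $i\succeq k$ if $i=k$ or $\varepsilon_i-\varepsilon_k$ is a root occurring in $\mathfrak l$. The structure constants $\pm1,\pm2$ are non-zero in $K$, so $\succeq$ is transitive.

Let $\mathcal A$ be the associative unital $K_s$-algebra generated by $\mathfrak l$. It contains all diagonal matrices, because the $2n$ weights are distinct on $\mathrm{Lie}(S)$. It is therefore spanned by the matrix units $E_{ik}$ with $i\succeq k$. It is stable under conjugation by $H$, under $\mathrm{Gal}(K_s/K)$, and under taking symplectic adjoints.

Suppose that the radical of $\mathcal A$ is non-zero, and let $\mathcal J$ be its last non-zero power. Then $\mathcal J^2=0$ and $\mathcal J$ is stable under adjoints, so $\mathcal JK_s^{2n}$ is totally isotropic. This subspace is non-zero and $H$-invariant, and it is defined over $K$ by Galois descent. That contradicts the assumption.

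Thus $\succeq$ is an equivalence relation. Its classes give a decomposition $K_s^{2n}=V_1\oplus\cdots\oplus V_r$ with $\mathcal A=\prod\mathrm{End}(V_i)$, and $H$ permutes the summands. If $r=1$, then all roots occur in $\mathfrak l$ and $L=G$. Suppose that $r>1$.

Consider a unipotent element $u$ that permutes $\ell>1$ of the summands cyclically. As a module over $K_s[X]$, with $X$ acting by $u$, their sum is a direct sum of modules $K_s[X]/(X^\ell-1)^e$. Unipotence forces $X^\ell-1=(X-1)^\ell$. So $K$ has characteristic $p>0$, the number $\ell$ is a power of $p$, and $\ell$ divides the size of each Jordan block of $u$ on that sum.

Now $H$ contains unipotent elements of Jordan types $(2n)$ and $(2n-2,2)$. Indeed, the products of the simple root elements with parameter $1$ in $\Sp_{2n}$ and in $\Sp_{2n-2}\times\Sp_2$ have these types. The first element must permute the summands transitively. Hence $r$ is a power of $p$ dividing $2n$, and $r\ge3$. But then $p$ divides neither $2n-2$ nor $2$, so the second element preserves every summand. It therefore has at least three Jordan blocks, which is absurd.
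\end{proof}

Both theorems will be deduced from the next statement.

\begin{prop}[Main Proposition]\label{prop:main}
Let $H\le\Sp_{2n}(K)$ be Zariski dense. Suppose that $H$ contains an $\Sp_{2n}(K)$-conjugate of $d(0)$, and one of $d(\tau_1,\tau_2)$ for all $\tau_1,\tau_2\in A$. Let $N$ be a normal subgroup of $H$ containing a non-trivial transvection. Then $\Ep_{2n}(I)\le N$ for some non-zero ideal $I$ of $A$.
\end{prop}

Fix such $H$ and $N$. Let $j\in H$ be a conjugate of $d(0)$, and put $s=j^2$. There is a non-degenerate plane $P\subset V$ such that $j$ preserves $P$, is trivial on $P^\perp$, and has square $-1$ on $P$. As $n\ge2$, the involution $s$ is not scalar. Let $\mathcal C$ be its conjugacy class in $G$ and $\Sigma$ its conjugacy class in $H$. The variety $\mathcal C$ is irreducible, and $\Sigma$ is dense in it.

\begin{lem}\label{lem:inv}
For each $\sigma\in\mathcal C$, the form $(x,y)\mapsto\ip x{\sigma y}$ is alternating. If $0\ne v\in V$ and $\Sigma'\subset\Sigma$ is dense in $\mathcal C$, then the vectors $\sigma v$, $\sigma\in\Sigma'$, span $v^\perp/Kv$.
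\end{lem}

\begin{proof}
We have $\ip x{\sigma x}=\ip{\sigma x}{\sigma^2x}=-\ip x{\sigma x}$, which gives the first claim. In particular $\sigma v\in v^\perp$.

By density, it suffices to prove the second claim over $\overline K$, with $\mathcal C$ in place of $\Sigma'$. The span is then invariant under the stabiliser of $v$ in $G$, which acts irreducibly on $v^\perp/\overline Kv$. It is non-zero because $s$ is not scalar.
\end{proof}

The elements $d(\tau_1,\tau_2)$ are used only in the following lemma.

\begin{lem}\label{lem:trace}
Let $x,v\in V$ span a totally isotropic plane, and let $b\in K^\times$. If a subring $\Lambda$ of $K$ contains $b\ip x{\sigma v}^2$ for every $\sigma\in\Sigma$, then $cA\subset\Lambda$ for some $c\in K^\times$.
\end{lem}

\begin{proof}
Let $G$ act on the regular functions on $\mathcal C$ by $(gf)(\sigma)=f(g^{-1}\sigma g)$. By Lemma \ref{lem:inv}, the formula
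$$
 \Theta\big((y\wedge y')(z\wedge z')\big)(\sigma)=\ip y{\sigma y'}\ip z{\sigma z'}
$$
defines an equivariant linear map $\Theta$ on $\mathrm{Sym}^2(\bigwedge^2\overline K^{2n})$, and the function $\varphi=b\,\Theta((x\wedge v)^2)$ is non-zero. Let $W$ be the $G$-module generated by $\varphi$.

Since $H$ is dense, $W$ has a basis $\varphi_1,\ldots,\varphi_r$ consisting of $H$-translates of $\varphi$. Every $H$-translate of $\varphi$ maps $\Sigma$ into $\Lambda$. Since $\Sigma$ is dense, there are $\sigma_1,\ldots,\sigma_r\in\Sigma$ with $D=\det(\varphi_i(\sigma_k))\ne0$. For $h\in H$, expand $h\varphi_i$ in our basis and evaluate at the $\sigma_k$. By Cramer's rule the coefficients lie in $D^{-1}\Lambda$. Hence
\begin{equation}\label{eq:trace}
 D\cdot\mathrm{tr}(h|_W)\in\Lambda\qquad\text{for all }h\in H.
\end{equation}

Consider the torus that multiplies $e_{\pm1}$ by $z_1^{\pm1}$ and $e_{\pm2}$ by $z_2^{\pm1}$, and fixes the other basis vectors. Its weights on $\mathrm{Sym}^2(\bigwedge^2\overline K^{2n})$ have the form $z_1^iz_2^k$ with $|i|,|k|\le2$. The weight space of $z_1^2z_2^2$ is spanned by $(e_1\wedge e_2)^2$. By Witt's theorem, $\Theta((e_1\wedge e_2)^2)$ is a non-zero multiple of a translate of $\varphi$, so this weight occurs in $W$ exactly once. The character of $W$ is invariant under each inversion $z_i\mapsto z_i^{-1}$. Putting $\tau_i=z_i+z_i^{-1}$, we get
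$$
 \mathrm{tr}\big(d(\tau_1,\tau_2)|_W\big)=Q(\tau_1,\tau_2),
$$
where $Q$ is an integer polynomial of degree $2$ in each variable, in which $\tau_1^2\tau_2^2$ has coefficient $1$.

By \eqref{eq:trace}, the additive group $D^{-1}\Lambda$ contains $Q(A\times A)$. For $\tau\in A$ it therefore contains
$$
 f(\tau)=Q(\tau,1)-2Q(\tau,0)+Q(\tau,-1).
$$
The polynomial $f$ is quadratic with leading coefficient $2$, so $D^{-1}\Lambda$ also contains $f(\tau+1)-f(\tau)-f(1)+f(0)=4\tau$. Take $c=4D$.
\end{proof}

We say that a statement holds \emph{for all small $\lambda$} if it holds for all $\lambda$ in some non-zero ideal of $A$. Since $A$ is a domain, finitely many such statements hold simultaneously for all small $\lambda$. Clearing denominators shows two further things. Each set $cA$ with $c\in K^\times$ contains all small $\lambda$. And if $f\in K[X]$ has no constant term, then $f(\lambda)$ lies in any prescribed non-zero ideal for all small $\lambda$.

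\begin{defn}
A non-zero vector $v\in V$ is \emph{full} if for each $w\in v^\perp$ we have $T(v,\lambda w,0)\in N$ for all small $\lambda$.
\end{defn}

By \eqref{eq:conj} and \eqref{eq:sym}, the set of full vectors is invariant under $H$ and under non-zero scalars.

\begin{lem}\label{lem:full}
Let $0\neq v\in V$. Suppose that $N$ contains $t_v(a)$ with $a\ne0$, and some $T(v,w_0,c_0)$ with $w_0\notin Kv$. Then $v$ is full.
\end{lem}

\begin{proof}
Let $M\subset v^\perp/Kv$ consist of the classes of those $w$ for which $T(v,w,c)\in N$ for some $c$. By \eqref{eq:prod}, $M$ is an additive group.

Let $\sigma\in\Sigma$ and $x=\sigma v$. The transvection $t_x(a)$ lies in $N$, and it fixes $v$ by Lemma \ref{lem:inv}. So if $T(v,w,c)\in N$, then \eqref{eq:prod} and \eqref{eq:conj} show that $N$ contains
\begin{equation}\label{eq:key}
 [t_x(a),T(v,w,c)]=T(v,\mu x,-\mu^2/a),\qquad\text{where }\mu=a\ip xw.
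\end{equation}
In particular, $M$ is stable under the map $w\mapsto a\ip{\sigma v}{w}\sigma v$.

By Lemma \ref{lem:inv}, we may choose $\sigma_0\in\Sigma$ so that $x_0=\sigma_0v$ satisfies $\ip{x_0}{w_0}\ne0$. Then $x_0$ and $v$ span a totally isotropic plane, and the additive group
$$
 B=\{\lambda\in K:\lambda x_0\in M\}
$$
is non-zero. Applying the above map for $\sigma$, and then for $\sigma_0$, multiplies $\lambda x_0$ by $-a^2\ip{x_0}{\sigma v}^2$. Thus the ring $\Lambda=\{\mu\in K:\mu B\subset B\}$ contains $a^2\ip{x_0}{\sigma v}^2$ for every $\sigma\in\Sigma$. By Lemma \ref{lem:trace}, $B$ contains all small $\lambda$.

The elements $\sigma\in\Sigma$ with $\ip{\sigma v}{x_0}\ne0$ form the intersection of $\Sigma$ with a non-empty open subset of $\mathcal C$, so they are dense. By Lemma \ref{lem:inv}, among the corresponding vectors $\sigma v$ there are $x_1,\ldots,x_{2n-2}$ which together with $v$ form a basis of $v^\perp$. Applying \eqref{eq:key} to multiples of $x_0$, we find that
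$$
 T(v,\mu x_i,-\mu^2/a)\in N\qquad\text{for all small }\mu\quad(1\le i\le 2n-2).
$$
Some product $\ip{x_i}{x_k}$ is non-zero. Hence \eqref{eq:comm} gives $t_v(\lambda)\in N$ for all small $\lambda$. It follows that $T(v,\mu x_i,0)\in N$ for all small $\mu$.

Finally, let $w=\beta v+\sum\beta_ix_i$ be any vector of $v^\perp$. By \eqref{eq:prod}, there is $\gamma\in K$ such that
$$
 T(v,\lambda w,0)=t_v(2\beta\lambda+\gamma\lambda^2)\prod_iT(v,\lambda\beta_ix_i,0)
$$
for every $\lambda$. For all small $\lambda$, each factor on the right lies in $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We first find one full vector. Let $1\ne t_y(c)\in N$, and write $y=x+v$ with $x\in P$ and $v\in P^\perp$. Since $j$ is not scalar on $P$, the conditions $v\ne0$ and $\ip x{jx}\ne0$ define a non-empty open set of vectors $y$. After conjugating the transvection in $H$, we may assume that they hold. Now $sy=v-x$ is orthogonal to $y$, and $N$ contains
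$$
 t_y(c)\,t_{sy}(-c)=T(v,2cx,0).
$$
It also contains the $j$-conjugate $T(v,2c\,jx,0)$ of this element, and their commutator $t_v(8c^2\ip x{jx})\ne1$. By Lemma \ref{lem:full}, $v$ is full.

Next we claim:
\begin{itemize}
\item[$(*)$] if $u,u'$ are full and $\ip u{u'}\ne0$, then all non-zero vectors of $Ku+Ku'$ are full.
\end{itemize}
Let $z\ne0$ be orthogonal to $u$ and $u'$. By \eqref{eq:sym}, $N$ contains $T(z,\lambda u,0)$ and $T(z,\lambda u',0)$ for some $\lambda\ne0$. Their commutator is a non-trivial transvection along $z$, and $u\notin Kz$. So $z$ is full by Lemma \ref{lem:full}. Since $n\ge2$, there are two such vectors $z,z'$ with $\ip z{z'}\ne0$. Repeating the argument with $z,z'$ in place of $u,u'$ proves $(*)$.

Now let $z$ be any non-zero vector. By density, there is $h\in H$ such that $hv$ is orthogonal neither to $v$ nor to $z$. Let $v'$ be the multiple of $hv$ with $\ip v{v'}=1$. It is full, and
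$$
 z=\alpha v+\beta v'+w,\qquad\text{with }\alpha\ne0\text{ and }w\perp v,v'.
$$
Choose $\lambda\ne0$ with $T(v,\lambda w,0)\in N$. This element sends $v'$ to $v'+\lambda w$, which is therefore full. Applying $(*)$ to this vector and $v$ shows that $\lambda\alpha v+v'+\lambda w$ is full. Its product with $v'$ is $\lambda\alpha\ne0$, so a second application of $(*)$ shows that $\lambda z$ is full.

Thus all non-zero vectors are full. In particular, each of the finitely many families $T(e_i,\lambda e_k,0)$, $k\ne-i$, lies in $N$ for all small $\lambda$.
\end{proof}

\section{The proofs of Theorems \ref{thm:field} and \ref{thm:ring}}

\begin{proof}[Proof of Theorem \ref{thm:field}]
By Jordan's theorem, we may assume that $K$ is infinite. Let $H\le\Sp_{2n}(K)$ be conjugation complete, and suppose that it preserves no non-zero totally isotropic subspace. By Lemma \ref{lem:dense}, $H$ is Zariski dense. Proposition \ref{prop:main} applies with $A=K$ and $N=H$. The only non-zero ideal is $K$, so $H=\Ep_{2n}(K)=\Sp_{2n}(K)$. This proves the first statement.

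Suppose that $\delta\in K$ is a non-square. For $z\in K^\times$, put
$$
 \tau=2\,\frac{1+\delta z^2}{1-\delta z^2},\qquad\text{so that}\qquad \tau^2-4=\delta\Big(\frac{4z}{1-\delta z^2}\Big)^2.
$$
This gives infinitely many $\tau$ for which $X^2-\tau X+1$ is irreducible over $K$. Choose $n$ distinct ones. Every subspace of $K^{2n}$ invariant under $d(\tau_1,\ldots,\tau_n)$ is then a sum of some of the planes $Ke_i+Ke_{-i}$, so it is non-degenerate. A conjugation complete subgroup contains a conjugate of this element, and hence preserves no non-zero totally isotropic subspace. By the first statement, it is the whole group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
The condition is necessary because $\Sp_{2n}(A/\mathfrak m)$ is a quotient of $\Ep_{2n}(A)$.

Suppose that the condition holds but $\Ep_{2n}(A)$ is not IG. The condition passes to quotient rings. As $A$ is Noetherian, we may replace it by a quotient and assume that $\Ep_{2n}(A/J)$ is IG for every non-zero ideal $J$. Let $H$ be a proper conjugation complete subgroup of $\Ep_{2n}(A)$.

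For $J\ne0$, Lemma \ref{lem:classical}(a) shows that $\Ep_{2n}(A)/\Ep_{2n}(A,J)$ is a central extension of $\Ep_{2n}(A/J)$, so it is IG. Consequently, for every $J\ne0$:
\begin{enumerate}
\item[(i)] $H$ does not contain $\Ep_{2n}(A,J)$;
\item[(ii)] $\Ep_{2n}(A,J)$ is not IG, and so is neither abelian nor finite.
\end{enumerate}

If $J^2=0$, then $\Sp_{2n}(A,J)$ is abelian. By (ii), the ring $A$ is therefore reduced. Let $\mathfrak p$ be a minimal prime, and let $\mathfrak a$ be the intersection of the other minimal primes, with $\mathfrak a=A$ if there are none. Then $\mathfrak a\ne0$ and $\mathfrak a\cap\mathfrak p=0$. Hence reduction modulo $\mathfrak p$, which we denote by a bar, is injective on $\Sp_{2n}(A,\mathfrak a)$. By (ii), the domain $\bar A$ is infinite. Let $K$ be its fraction field.

The group $\bar H$ is conjugation complete in $\Ep_{2n}(\bar A)$. Choose a maximal ideal $\mathfrak m\supset\mathfrak p$. By hypothesis, $\bar H$ maps onto $\Sp_{2n}(A/\mathfrak m)$, which spans the full matrix algebra over $A/\mathfrak m$. So $\bar H$ contains $4n^2$ matrices whose coordinate determinant is non-zero modulo $\mathfrak m$, and hence non-zero in $K$. Thus $\bar H$ is irreducible on $K^{2n}$, and it is Zariski dense by Lemma \ref{lem:dense}.

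Put $N=H\cap\Sp_{2n}(A,\mathfrak a)$. For $0\ne a\in\mathfrak a$, this normal subgroup of $H$ contains a conjugate of $t_{e_1}(a)$, whose reduction is a non-trivial transvection. By Proposition \ref{prop:main}, there is a non-zero ideal $I'$ of $\bar A$ with $\Ep_{2n}(I')\le\bar N$. Since $\bar A$ is a domain, the ideal
$$
 I=\{a\in\mathfrak a:\bar a\in I'\}
$$
is non-zero. Both $\Ep_{2n}(I)$ and $N$ lie in $\Sp_{2n}(A,\mathfrak a)$, where reduction is injective. Therefore $\Ep_{2n}(I)\le N$, and Lemma \ref{lem:classical}(b) gives $\Ep_{2n}(A,I^2)\le H$. As $A$ is reduced, $I^2\ne0$. This contradicts (i).
\end{proof}

\end{document}
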